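\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ang}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm}{Theorem}

\title{Thick damping gives polynomial energy decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the energy of the Klein--Gordon equation on $\RR^n$ with bounded damping $\gamma\geq0$ decays polynomially if and only if $\gamma$ has a positive lower bound on a thick set. The rate is at least $t^{-1/2}$ if this set contains a relatively dense family of equal balls, or if it is periodic and merely measurable. The last case rests on a Strichartz estimate without loss on $\torus^n$, which we prove in every dimension for some exponent $p>2$.
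\end{abstract}

\maketitle

\section{Introduction}

Let $m>0$ and $0\leq\gamma\in L^\infty(\RR^n)$, and let $u$ solve the damped Klein--Gordon equation
\begin{equation}\label{KG}
(\partial_t^2+\Delta+m+\gamma(x)\partial_t)u=0,\qquad \Delta=-\sum\partial_{x_j}^2 .
\end{equation}
We ask for which $\gamma$ there are $C,\beta>0$ such that
\begin{equation}\label{decay}
\norm{(u(t),u_t(t))}_{H^1\times L^2}\leq C(1+t)^{-\beta}\norm{(u(0),u_t(0))}_{H^2\times H^1},\qquad t\geq 0.
\end{equation}
A measurable set $\Omega\subset\RR^n$ is \emph{thick} if $\inf_x|\Omega\cap B(x,L)|>0$ for some $L$, or equivalently if
$$
d(\Omega)=\liminf_{L\to\infty}\ \inf_x\frac{|\Omega\cap B(x,L)|}{|B(x,L)|}>0 .
$$
Two classes of thick sets will play a special role:
\begin{itemize}
\item[(A)] $\Omega\supset\bigcup_jB(x_j,2r)$, where $r>0$ and $\bigcup_jB(x_j,L)=\RR^n$ for some $L$;
\item[(B)] $\Omega$ is $2\pi\ZZ^n$-invariant and has positive measure.
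\end{itemize}

Suppose that $\gamma\geq\ep>0$ on $\Omega$. Burq--Joly \cite{BJ} proved logarithmic decay under (A), and Inami--Suzuki \cite{IS} showed that logarithmic decay is equivalent to thickness. Wunsch \cite{W} proved \eqref{decay} with $\beta=1/2$ when $\Omega$ is both periodic and open. His deduction of decay applies to any set from which the Schr\"odinger equation is observable. It therefore covers (B) for $n=2$, by Le Balc'h--Martin \cite{LM} (see also Burq--Zworski \cite{BZw}), and uniformly continuous dampings satisfying the comb geometric control condition of Green--Kleinhenz \cite{GK}. Green--Kleinhenz ask whether thickness alone gives polynomial decay \cite[Question~2]{GK}.

We show that it does. Moreover, the rate $t^{-1/2}$ survives the removal of either periodicity or openness, in every dimension.

\begin{theorem}\label{thm:decay}
Suppose that $\gamma\geq\ep>0$ a.e.\ on a thick set $\Omega$, and let $0<\theta<d(\Omega)$. Then \eqref{decay} holds with
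$$
\beta=\frac{\theta}{2(\theta+n-1)} .
$$
If $\Omega$ satisfies \textup{(A)} or \textup{(B)}, then \eqref{decay} holds with $\beta=1/2$.

Conversely, if \eqref{decay} holds with any function tending to zero in place of $(1+t)^{-\beta}$, then $\{\gamma\geq\ep\}$ is thick for some $\ep>0$.
\end{theorem}

Thus a damping that is uniformly continuous, or periodic, gives either the rate $t^{-1/2}$ or no rate at all.

As in \cite{W}, decay comes from an observability estimate by way of a resolvent estimate. Put $\alpha=0$ if $\Omega$ satisfies (A) or (B), and $\alpha=(n-1)/(2\theta)$ otherwise.

\begin{theorem}\label{thm:obs}
Let $\Omega$ be thick. For all $\lambda\in\RR$ and $u\in H^2(\RR^n)$,
$$
(\Delta-\lambda)u=f\ \Longrightarrow\ \norm{u}\leq C\ang{\lambda}^{\alpha}\big(\norm{f}+\norm{u}_{L^2(\Omega)}\big),
$$
with $C$ independent of $\lambda$.
\end{theorem}

By Miller's resolvent criterion \cite[Theorem~5.1]{M}, case (A) also answers \cite[Question~1]{GK}: every bounded, uniformly continuous, relatively dense weight observes the Schr\"odinger equation.

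\begin{theorem}\label{thm:res}
Let $\gamma\geq\ep>0$ a.e.\ on a thick set $\Omega$. For all $s\in\RR$ and $u\in H^2(\RR^n)$,
$$
(\Delta+m+is\gamma-s^2)u=f\ \Longrightarrow\ \norm{u}\leq C\ang{s}^{1+4\alpha}\norm{f}.
$$
\end{theorem}

For general thick sets and in case (A), Theorem~\ref{thm:obs} follows from a short subharmonicity argument in complex time. Case (B) is harder, because one must prevent waves from concentrating on sets of small measure. This is done by the following estimate.

\begin{theorem}\label{thm:str}
For every $n$ there are $p>2$ and $C$ such that, for all $v\in L^2(\torus^n)$,
$$
\norm{e^{-it\Delta}v}_{L^p(\torus\times\torus^n)}\leq C\norm{v}_{L^2(\torus^n)} .
$$
\end{theorem}

Bourgain \cite{B} conjectured this for all $p<2(n+2)/n$, and Bourgain--Demeter \cite{BD} proved it with an arbitrarily small loss of derivatives. For $n=1$ it is due to Zygmund \cite{Z} when $p\leq4$, and to Deng--Fan--Guo--Guo--Luo \cite{DFGGL} when $p<6$. In general dimension no exponent $p>2$ seems to have been known, even for eigenfunctions. Burq--Zhu \cite{BZh} showed that any such exponent implies their conjecture that Schr\"odinger propagators with bounded potentials on $\torus^n$ are observable from all space-time sets of positive measure. Theorem~\ref{thm:str} thus proves that conjecture as well.

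We do not know whether $\beta=1/2$ is admissible for \emph{every} thick set when $n\geq2$. Nor do we claim that $1/2$ is optimal; for comparison, damping by the indicator function of a strip in $\torus^2$ gives the exponent $2/3$ \cite{AL,S}.

Throughout, $\torus^n=\RR^n/2\pi\ZZ^n$ carries its probability measure, $D=i^{-1}\nabla_x$, $U(t)=e^{-it\Delta}$, and $\norm{\cdot}$ is the $L^2$ norm. We write $X\lesssim Y$ for $X\leq CY$, and $X\asymp Y$ for $X\lesssim Y\lesssim X$. We will often use the Galilean identity
\begin{equation}\label{gal}
|e^{-it(D-\xi)^2}v(x)|=|U(t)v(x+2t\xi)| .
\end{equation}

\section{Proofs of main results}

\subsection{Strichartz estimate}

A \emph{wave} is a function $u=\sum_{\zeta\in\ZZ^n}c_\zeta e^{i(\zeta\cdot x-t|\zeta|^2)}$ in $L^2(\torus^{1+n})$. Fix a finite set $\Lambda\subset\ZZ^n$ and $0<\delta\leq1/10$. Let $K<\infty$ be the best constant in
$\int|u|^{2+2\delta}\leq K\norm{u}^{2+2\delta}$
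for waves with frequencies $\zeta\in\Lambda$. By H\"older's inequality, any two such waves satisfy
\begin{equation}\label{holder}
\int|v|^2|v'|^{2\delta}\leq K\norm{v}^2\norm{v'}^{2\delta}.
\end{equation}
We will prove that
\begin{equation}\label{goal}
K\leq1+C\delta J^{2/3}K,\qquad J=8\delta^{-1}\log(1/\delta),
\end{equation}
where $C$ depends only on $n$. For $\delta$ small this gives $K\leq2$ for every $\Lambda$, which is Theorem~\ref{thm:str}.

The idea is to arrange the oscillating parts of $|u|^2$ in a tree. Parts that travel with different velocities are almost orthogonal, much as in the high-low method of Guth--Maldague--Wang \cite{GMW}, so a convex functional decreases at each branching. We use this decrease twice: first to discard the tree below depth $J$, and then to improve the resulting bound $J$ to $J^{2/3}$.

\subsubsection*{Weights}
Fix a wave $u$ with frequencies in $\Lambda$ and $\norm{u}=1$. Put $\rho=|u|^2$ and $\mu(S)=\sum_{\zeta\in S}|c_\zeta|^2$. Let $R$ be a large power of $2$, depending only on $n$, and let $r_k=2^k/R$ for $k\geq0$. Constants written $C_n$ are independent of $R$. No constant depends on $\delta$, $\Lambda$ or $u$.

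We identify kernels on $\RR^n$ with convolution operators in $x$. Let $\PP_y(x)=c_ny(y^2+|x|^2)^{-(n+1)/2}$ be the Poisson kernel and let $P_k=\PP_{1/r_k}$. Then
\begin{equation}\label{poisson}
P_k(x+z)\leq(1+r_k|z|)^{n+1}P_k(x),\qquad P_kP_l\leq2P_k\quad(l\geq k).
\end{equation}
Choose a real, even $\phi\in C_c^\infty(B(0,1))$ with $\norm{\phi}=1$. Set $\phi_k=r_k^{-n/2}\phi(\cdot/r_k)$ and $\kappa_k=(2\pi)^{-n}|\widehat{\phi_k}|^2$, an even probability density. Expanding in Fourier series gives
\begin{equation}\label{window}
\int_{\RR^n}|\phi_k(D-\xi)v|^2\,d\xi=\kappa_k|v|^2 .
\end{equation}
By Minkowski's inequality, the moment of order $n+1$ of $\kappa_j\kappa_{j+1}\cdots\kappa_l$ is $O(r_j^{-n-1})$. So \eqref{poisson} gives
\begin{equation}\label{stable}
\kappa_j\kappa_{j+1}\cdots\kappa_lP_k\asymp P_k\qquad(k\leq j\leq l).
\end{equation}
For $S\subset\RR^n$ define
$$
f_k(t,x,\xi)=P_k|\phi_k(D-\xi)u|^2,\quad \rho_k(S)=\int_Sf_k\,d\xi,\quad \omega_k(S)=\rho_k(S)^{1-\delta}\mu(S)^\delta .
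$$
The last two are functions of $(t,x)$. By H\"older's inequality $\omega_k$ is superadditive on disjoint sets. By \eqref{window} and \eqref{stable}, $\omega_k(\RR^n)\asymp(P_k\rho)^{1-\delta}$.

These weights vary slowly along the flow: for $a\in\RR^n$ and $\tau\in\RR$,
\begin{equation}\label{transport}
f_k(t+\tau,x+2\tau a,\xi)\leq\big(1+|\tau|r_k(r_k+|\xi-a|)\big)^{C_n}f_k(t,x,\xi).
\end{equation}
By \eqref{poisson} it suffices to check this for $a=\xi$. Let $v=\phi_k(D-\xi)u$ and $b=|\tau|r_k^2$. After a smooth cutoff to $B(\xi,2r_k)$, the multiplier $e^{-i\tau(D-\xi)^2}-1$ has kernel bounded by $BP_k$, where $B=C_nb(1+b)^{n+1}$. Thus \eqref{gal} gives $|v(t+\tau,\cdot+2\tau\xi)|\leq|v(t)|+BP_k|v(t)|$. Since $P_k(P_k|v|)^2\leq2P_k|v|^2$, we obtain \eqref{transport} with the factor $(1+2B)^2\leq(1+b)^{C_n}$.

\subsubsection*{Reduction to a tree}
Choose $0\leq\psi\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$, and put $u_{k,a}=\psi((D-a)/r_k)u$ for $a\in r_k\ZZ^n$. A \emph{pair of scale $k$} is a pair $(a_1,a_2)$ of such points with $2^{k-2}\leq|a_1-a_2|\leq2^{k+2}$ and $u_{k,a_1},u_{k,a_2}\neq0$. There are finitely many pairs in all. Let $H_k$ be the sum of $u_{k,a_1}\overline{u_{k,a_2}}$ over the pairs of scale $k$.

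\begin{lemma}\label{lem:LP}
We have $\displaystyle\int\rho^{1+\delta}\leq1+C\delta\sum_k\int\frac{|H_k|^2}{\omega_k(\RR^n)}$.
\end{lemma}

\begin{proof}
Fix $t$. The function $V=\PP_y\rho$ is positive and harmonic in $(x,y)$, and tends to $1$ as $y\to\infty$. Two integrations by parts in $y$ give the classical Littlewood--Paley identity
$$
\int\rho^{1+\delta}\,dx=1+\delta(1+\delta)\int_0^\infty\!\!\int|y\nabla V|^2V^{\delta-1}\,dx\,\frac{dy}{y}.
$$
Write $\rho=1+\sum_{k\geq0}\chi(2^{-k}D)\rho$, with $\chi$ smooth and supported in $\{1/2\leq|\eta|\leq2\}$. For $R$ large, $\chi(2^{-k}D)\rho=\chi(2^{-k}D)H_k$. Put $b_k=2^ky$ and $\Theta_k(x)=2^{kn}(1+2^k|x|)^{-2n-2}$. Then $|y\nabla V|\lesssim\sum_kb_ke^{-b_k/4}\Theta_k|H_k|$, and by Cauchy--Schwarz
$$
|y\nabla V|^2\lesssim\sum_kb_k^{3/2}e^{-b_k/4}\,\Theta_k|H_k|^2 .
$$
The formula for $\PP_y$ shows that $V\gtrsim\min(b_k,b_k^{-n})P_k\rho$, and \eqref{poisson} shows that $\Theta_k\big((P_k\rho)^{\delta-1}\big)\lesssim(P_k\rho)^{\delta-1}$. The lemma follows, since $b^{3/2}e^{-b/4}\max(b^{-1},b^n)$ is integrable for $db/b$.
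\end{proof}

Consider the $2^n$ shifted dyadic grids
$$
\{2^j([0,1)^n+\ell+(-1)^je):\ j\in\ZZ,\ \ell\in\ZZ^n\},\qquad e\in\{0,1/3\}^n .
$$
Any set of diameter less than $2^j/3$ lies in a cube of side $2^j$ from one of them. To each pair of scale $k$ assign such a cube, of side $2^{k+5}$, containing $B(a_1,2^k)\cup B(a_2,2^k)$. Split the pairs into $O(1)$ classes so that within each class:
\begin{itemize}
\item the cubes belong to one grid, and distinct pairs have distinct cubes;
\item the scales are congruent modulo $\log_2(32R)$;
\item any two of the vectors $a_1-a_2$ make an angle at most $\pi/3$.
\end{itemize}
Fix a class, and identify it with its family $\QQ$ of cubes.

Let $Q\in\QQ$ have scale $k(Q)=l$ and pair $(a_1,a_2)$. For $i=1,2$, put $u_{Q,i}=u_{l,a_i}$, and let $Q_i$ be the union of the grid cubes of side $r_l$ that meet $B(a_i,(n+1)r_l)$. For $R$ large, $Q_1$ and $Q_2$ are disjoint and their closed $3r_l$-neighborhoods lie in $Q$. Put
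$$
Q_3=Q\setminus(Q_1\cup Q_2),\qquad b_Q=\min(\mu(Q_1),\mu(Q_2)).
$$
A cube of $\QQ$ strictly inside $Q$ has side at most $r_l$, so it lies in one of $Q_1,Q_2,Q_3$. For $i=1,2$ and $k\leq l$,
\begin{equation}\label{pieces}
\norm{u_{Q,i}}^2\leq\mu(Q_i),\qquad P_k|u_{Q,i}|^2\lesssim\rho_k(Q_i),\qquad|u_{Q,i}|^2\lesssim\rho_l(Q_i).
\end{equation}
The first bound is clear. For the second, \eqref{window} and \eqref{stable} give $P_k|u_{Q,i}|^2\lesssim\int P_k|\phi_k(D-\xi)u_{Q,i}|^2d\xi$. The integrand vanishes for $\xi\notin Q_i$. It is $\lesssim f_k$ by \eqref{poisson}, because $|\psi((D-a_i)/r_l)v|^2\lesssim P_l|v|^2$ for all $v$. The third bound follows from the second, since a reproducing kernel gives $|u_{Q,i}|^2\lesssim P_l|u_{Q,i}|^2$.

Given a subfamily $\FF\subset\QQ$, define
$$
g_k(S)=\sum_{\substack{Q\in\FF,\ Q\subset S\\k(Q)=k}}u_{Q,1}\overline{u_{Q,2}},\qquad h_k(S)=\frac{g_k(S)}{\omega_k(S)},\qquad E_k(S)=\int\frac{|g_k(S)|^2}{\omega_k(S)},
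$$
with the convention $0/0=0$, and let $\EE=\sum_kE_k(\RR^n)$. By Lemma~\ref{lem:LP}, \eqref{goal} will follow if we split $\QQ$ into two subfamilies, each satisfying
\begin{equation}\label{goal2}
\EE\lesssim KJ^{2/3}.
\end{equation}
If $Q\in\FF$ has scale $k$, then by \eqref{pieces} the integrand of $E_k(Q)$ is $\lesssim|u_{Q,1}|^2|u_{Q,2}|^{2\delta}\mu(Q_2)^{-\delta}$, and likewise with the indices exchanged. So \eqref{holder} gives
\begin{equation}\label{leaf}
E_{k(Q)}(Q)\lesssim Kb_Q .
\end{equation}
Also, by Cauchy--Schwarz and superadditivity,
\begin{equation}\label{subadd}
E_k(S)\leq\sum_{Q'}E_k(Q'),
\end{equation}
where $Q'$ runs over the maximal cubes of $\QQ$ of scale at least $k$ contained in $S$. The next lemma improves on this at each branching.

\begin{lemma}\label{lem:gain}
Let $R$ be large enough. For $Q\in\QQ$ and $k<k(Q)$, the gain $G_k(Q)=\sum_{i=1}^3E_k(Q_i)-E_k(Q)$ satisfies
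$$
G_k(Q)\geq\frac1{10}\int|h_k(Q)|^2\min_{i=1,2}\omega_k(Q_i),\qquad G_k(Q)\geq\frac{\delta b_Q}{4\mu(Q)}E_k(Q).
$$
\end{lemma}

\begin{proof}
Let $l=k(Q)$. Write $g_i,h_i,\omega_i$ for the values of $g_k,h_k,\omega_k$ at $Q_i$, and $h,\omega$ for the values at $Q$. Put $w=\min(\omega_1,\omega_2)$. Expanding the squares shows that
\begin{equation}\label{variance}
G_k(Q)=\int\sum_{i=1}^3\omega_i|h_i-h|^2+\int\Big(\omega-\sum_{i=1}^3\omega_i\Big)|h|^2 .
\end{equation}

Consider the measure preserving flow $\Phi_\tau(t,x)=(t,x)+2^{-k-l}\tau(1,2a_1)$. Each Fourier mode of $g_i$ comes from a pair $(a_1',a_2')$ of scale $k$ and from points $\zeta_1,\zeta_2\in Q_i$ with $|\zeta_j-a_j'|\leq nr_k$. Its frequency in $\tau$ is
$$
-2^{-k-l}(\zeta_1-\zeta_2)\cdot(\zeta_1+\zeta_2-2a_1).
$$
Up to an error $C_n/R$, this is $0$ when $i=1$. When $i=2$ it is, up to the same error, $2^{1-k-l}(a_1'-a_2')\cdot(a_1-a_2)$, which is at least $1/16$ by the angle condition. So $g_1\overline{g_2}$ has no $\tau$-frequency in $[-1/32,1/32]$. Fix a Schwartz function $\varphi$ with integral $1$ and Fourier support in that interval. With $W=1/\max(\omega_1,\omega_2)$ we then have
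$$
\int wh_1\overline{h_2}=\int g_1\overline{g_2}\,W=\int_\RR\varphi(\tau)\int g_1\overline{g_2}\,(W-W\circ\Phi_\tau)\,d\tau .
$$
By \eqref{transport}, $|W-W\circ\Phi_\tau|\leq\big((1+|\tau|/R)^{C_n}-1\big)W$. We now fix $R$ so large that this gives $|\int wh_1\overline{h_2}|\leq\frac14\int w|h_1h_2|$. Then $\int w|h_1|^2\leq2\int w|h_1-h_2|^2$, and hence
$$
\int w|h|^2\leq4\int w|h_1-h_2|^2+2\int w|h_1-h|^2\leq10\sum_{i=1}^2\int\omega_i|h_i-h|^2 .
$$
Together with \eqref{variance}, this yields
\begin{equation}\label{gain}
G_k(Q)\geq\int\Big(\frac w{10}+\omega-\sum_{i=1}^3\omega_i\Big)|h|^2,
\end{equation}
and the first assertion follows.

For the second, let $x_i=\rho_k(Q_i)/\rho_k(Q)$ and $y_i=\mu(Q_i)/\mu(Q)$. Since $x^{1-\delta}y^\delta\leq(1-2\delta)x+2\delta\sqrt{xy}$, we have
$$
\omega-\sum\omega_i\geq\delta\omega\sum(\sqrt{x_i}-\sqrt{y_i})^2 .
$$
At a given point choose $i\in\{1,2\}$ with $w=\omega_i$. If $x_i\geq y_i/4$, then $w\geq\omega y_i/4$. Otherwise $(\sqrt{x_i}-\sqrt{y_i})^2\geq y_i/4$. In both cases the bracket in \eqref{gain} is at least $\delta\omega y_i/4$, and $y_i\geq b_Q/\mu(Q)$.
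\end{proof}

\subsubsection*{Deep cubes}
Define the depth of $Q\in\QQ$ by
$$
N(Q)=\sum_{Q'\in\QQ,\ Q'\supsetneq Q}b_{Q'}/\mu(Q').
$$
The cubes containing a given point form a chain, and each summand is at most $1/2$. Hence, for every $j\geq0$,
\begin{equation}\label{packing}
\sum_{j\leq N(Q)<j+1}b_Q=\int\sum_{\substack{Q\ni\zeta\\j\leq N(Q)<j+1}}\frac{b_Q}{\mu(Q)}\,d\mu(\zeta)\leq2 .
\end{equation}
Take $\FF=\{N(Q)\geq J\}$. The second bound in Lemma~\ref{lem:gain} implies $E_k(Q)\leq e^{-\delta b_Q/(8\mu(Q))}\sum_iE_k(Q_i)$ for $k<k(Q)$. Descend the tree using this and \eqref{subadd} alternately, and apply \eqref{leaf} at scale $k$. We get
$$
\EE\lesssim K\sum_{Q\in\FF}e^{-\delta N(Q)/8}b_Q\lesssim K\delta^{-1}e^{-\delta J/8}=K .
$$
This proves \eqref{goal2} for the deep cubes.

\subsubsection*{Shallow cubes}
From now on $\FF=\{N(Q)<J\}$, so that $\sum_\FF b_Q\lesssim J$ by \eqref{packing}. For fixed $k$ the gains telescope, by \eqref{subadd}: their sum is at most the sum of $E_k(Q)$ over the cubes $Q\in\FF$ of scale $k$. Lemma~\ref{lem:gain} and \eqref{leaf} therefore give
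\begin{equation}\label{budget}
\sum_{Q\in\QQ}\ \sum_{k<k(Q)}\int|h_k(Q)|^2\min_{i=1,2}\omega_k(Q_i)\lesssim KJ .
\end{equation}
For $Q\in\FF$ define the following functions of $(t,x)$:
$$
z_Q=\min_{\substack{S\in\QQ\cup\{\RR^n\}\\S\supseteq Q}}|h_{k(Q)}(S)|,\qquad Z_Q=z_Q^2+\sum_{k<k(Q)}P_k|h_k(Q)|^2 .
$$
We claim that
\begin{equation}\label{stopping}
\EE\leq4\sum_{Q\in\FF}\int z_Q|u_{Q,1}u_{Q,2}| .
\end{equation}
Fix $k$ and $(t,x)$. Take the maximal cubes $S\in\QQ$ of scale at least $k$ with $|h_k(S)|<\frac12|h_k(\RR^n)|$. By superadditivity, they satisfy $\sum|g_k(S)|\leq\frac12|g_k(\RR^n)|$. The cubes $Q\in\FF$ of scale $k$ that lie in none of them thus satisfy $\sum|u_{Q,1}u_{Q,2}|\geq\frac12|g_k(\RR^n)|$, and each has $z_Q\geq\frac12|h_k(\RR^n)|$. This proves \eqref{stopping}.

To sum over scales we need an inequality of Bessel type.

\begin{lemma}\label{lem:bessel}
We have $\displaystyle\sum_{Q\in\FF}\int\big(|u_{Q,1}|^2+|u_{Q,2}|^2\big)\,z_Q^2Z_Q^{-1/2}\lesssim(K\EE)^{1/2}$.
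\end{lemma}

\begin{proof}
Let $L$ be the largest scale in $\QQ$. Put $y_l=1/r_l$ for $0\leq l\leq L$ and $y_{L+1}=0$. Define
$$
T_l=\kappa_l\PP_{y_l-y_{l+1}},\qquad F_l(t,x,\xi_l,\dots,\xi_L)=P_l\Big|\prod_{j=l}^L\phi_j(D-\xi_j)u\Big|^2,
$$
and $F_{L+1}=\rho$. Each $T_l$ is an even probability kernel. By \eqref{window} and \eqref{stable},
\begin{equation}\label{chain}
\int F_l\,d\xi_l=T_lF_{l+1},\qquad\int F_l\,d\xi_{l+1}\cdots d\xi_L\asymp f_l,\qquad T_{l-1}\cdots T_k\lesssim P_k ,
\end{equation}
the last for $k<l\leq L+1$. Moreover, for $l<L$, $F_l$ vanishes unless $|\xi_l-\xi_{l+1}|\leq3r_l$.

Let $e_k(t,x,\xi)=z_Q^2$ if $\xi$ lies in a cube $Q\in\FF$ of scale $k$, and let $e_k=0$ otherwise. Put
$$
e_{k,l}(t,x,\xi_l)=\max_{|\xi-\xi_l|\leq3r_l}e_k(t,x,\xi),\qquad B_l=\sum_{k<l}T_{l-1}\cdots T_ke_{k,l},
$$
where for $l=L+1$ the maximum is over all $\xi$. Below, $e_l$ is evaluated at $\xi_l$. Where $F_l\neq0$, the set defining $e_{k,l}$ lies in the one defining $e_{k,l+1}$, so
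$$
e_l+B_l\leq\widetilde B:=e_{l,l+1}+\sum_{k<l}T_{l-1}\cdots T_ke_{k,l+1}.
$$
The function $\widetilde B$ is independent of $\xi_l$, and $T_l\widetilde B=B_{l+1}$. Integrating in all variables and using Jensen's inequality, we find
$$
\int F_l\sqrt{e_l+B_l}\leq\int F_{l+1}\,T_l\sqrt{\widetilde B}\leq\int F_{l+1}\sqrt{B_{l+1}} .
$$
Since $\sqrt{e+B}-\sqrt B\geq e/(2\sqrt{e+B})$, telescoping gives
\begin{equation}\label{tele}
\sum_{l=0}^L\int F_l\,\frac{e_l}{\sqrt{e_l+B_l}}\leq2\int\rho\sqrt{B_{L+1}} .
\end{equation}

Let $Q\in\FF$ have scale $l$, and let $\xi_l\in Q_1\cup Q_2$. For $k<l$, every cube contributing to $e_{k,l}$ lies in $Q$, so $e_{k,l}\leq|h_k(Q)|^2$ by the definition of $z$. Thus $e_l=z_Q^2$ and $e_l+B_l\lesssim Z_Q$. By \eqref{chain} and \eqref{pieces}, the left side of \eqref{tele} controls the sum in the lemma.

On the right side, $B_{L+1}\lesssim\sum_kP_k|h_k(\RR^n)|^2$, while $P_k(\rho^{1-\delta})\leq(P_k\rho)^{1-\delta}\lesssim\omega_k(\RR^n)$. Therefore
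$$
\Big(\int\rho\sqrt{B_{L+1}}\Big)^2\leq\int\rho^{1+\delta}\int\rho^{1-\delta}B_{L+1}\lesssim K\EE ,
$$
which completes the proof.
\end{proof}

Now put $v_Q=\min_i|u_{Q,i}|$ and $w_Q=\min_i|u_{Q,i}|^{2-2\delta}\mu(Q_i)^\delta$, with $i\in\{1,2\}$. By \eqref{pieces} and Jensen's inequality, $P_kw_Q\lesssim\min_i\omega_k(Q_i)$ for $k<k(Q)$. Also $w_Q\lesssim\omega_{k(Q)}(Q)$, so $\int w_Qz_Q^2\lesssim E_{k(Q)}(Q)$. Hence \eqref{budget} and \eqref{leaf} give
$$
\sum_{Q\in\FF}\int w_QZ_Q\lesssim KJ .
$$
Next, bounding $v_Q$ by the piece with the smaller $\mu(Q_i)$ and using \eqref{holder},
$$
\sum_{Q\in\FF}\int\frac{v_Q^4}{w_Q}\leq\sum_{Q\in\FF}\sum_{i=1}^2\int v_Q^2|u_{Q,i}|^{2\delta}\mu(Q_i)^{-\delta}\leq2K\sum_{Q\in\FF}b_Q\lesssim KJ .
$$
The integrand in \eqref{stopping} factors as
$$
\Big(\max_i|u_{Q,i}|^2z_Q^2Z_Q^{-1/2}\Big)^{1/2}\,(w_QZ_Q)^{1/4}\,(v_Q^4/w_Q)^{1/4}.
$$
H\"older's inequality and Lemma~\ref{lem:bessel} now give $\EE\lesssim(K\EE)^{1/4}(KJ)^{1/2}$. Since $\EE$ is finite, this is \eqref{goal2}. Theorem~\ref{thm:str} is proved.\qed

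\subsection{Rough sets on the torus}

The next proposition follows from Theorem~\ref{thm:str} and the criterion of Burq--Zhu \cite{BZh}. We give a short proof for completeness. It uses their reduction of dimension and their uniqueness argument, together with a localization device of Lindner--Seidel \cite{LS}.

For $0\leq w\leq1$ on $\torus^{1+n}$, let $I(w)$ be the infimum of $\int w|u|^2/\norm{u}^2$ over all nonzero waves. With $q=p/(p-2)<\infty$, Theorem~\ref{thm:str} gives
\begin{equation}\label{cont}
\Big|\int(w-w')|u|^2\Big|\leq C\norm{w-w'}_{L^q}\norm{u}^2 .
\end{equation}

\begin{proposition}\label{prop:torus}
If $0\leq w\leq1$ and $\int w>0$, then $I(w)>0$.
\end{proposition}

\begin{proof}
A nonzero wave cannot vanish on a set of positive measure. Indeed, write it as $\sum_{N\geq0}e^{-itN}u_N(x)$. By the uniqueness theorem for Hardy spaces in $t$, all the trigonometric polynomials $u_N$ would vanish on a set of positive measure.

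Suppose the proposition is false. Choose a counterexample $w$ for which the span $V\subset\RR^n$ of its spatial frequencies has least dimension. Let $\Pi$ be the orthogonal projection onto $V$; the set $\Pi\ZZ^n$ is discrete. By \eqref{gal}, translating the frequencies of a wave by $-\zeta\in\ZZ^n$ replaces $w$ by $w_\zeta(t,x)=w(t,x+2t\zeta)$, which depends only on $\Pi\zeta$. Frequencies in distinct cosets of $V$ do not interact in $\int w|u|^2$. So there are unit waves $u_j$, each with frequencies in one coset, such that $\int w|u_j|^2\to0$.

For each $B$, the part of $u_j$ with $|\Pi\zeta|\leq B$ tends to zero. This part has boundedly many terms, so otherwise a subsequence has coefficients bounded away from zero at points $\zeta_j$ with $\Pi\zeta_j$ constant. After translation by $-\zeta_j$, a weak limit is a nonzero wave vanishing on the fixed set $\{w_{\zeta_j}>0\}$, which is impossible. We may therefore assume that $\int w|u_j|^2\leq2^{-j}$ and that all frequencies of $u_j$ satisfy $|\Pi\zeta|\geq j$.

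Given a wave $u\neq0$, split it into pieces $u_\square$ by partitioning $\ZZ^n$ into cubes of side $L$. The average of $\sum|u_\square|^2$ over the translates of the partition is the Fej\'er mean of $|u|^2$ in $x$. The Fej\'er means of $w$ converge in $L^q$. By \eqref{cont} there is thus $L=L_i$, independent of $u$, such that the quotient $\int w|u_\square|^2/\norm{u_\square}^2$ of some nonzero piece exceeds that of $u$ by at most $2^{-i}$.

Starting from $u_j$, pass to such pieces successively for $i=j,j-1,\dots,1$, and let $\zeta_j$ be a frequency of the last piece. For each $i\leq j$ we obtain a wave with quotient at most $2^{2-i}$ and frequencies within $nL_i$ of $\zeta_j$. Along a subsequence, $w_{\zeta_j}\to w'$ weak-$*$ and $\Pi\zeta_j/|\Pi\zeta_j|\to e\in V$. Then $0\leq w'\leq1$ and $\int w'=\int w$. Finite-dimensional compactness gives $I(w')\leq2^{2-i}$ for every $i$, so $w'$ is a counterexample too. But
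$$
\widehat{w_{\zeta_j}}(\tau,\eta)=\widehat w(\tau-2\eta\cdot\zeta_j,\eta),
$$
so by the Riemann--Lebesgue lemma the spatial frequencies of $w'$ lie in $V\cap e^\perp$. This contradicts the choice of $w$.
\end{proof}

\subsection{Observability estimate}

We return to $\RR^n$ and prove Theorem~\ref{thm:obs}. Put
$$
d\sigma=\frac{dt}{\pi(1+t^2)},\qquad O_\Omega(v)=\int_\RR\norm{U(t)v}_{L^2(\Omega)}^2\,d\sigma(t).
$$
The following lemma adapts the subharmonicity proof of the Logvinenko--Sereda theorem \cite{HJ}. The point is that its constant does not depend on $\xi$.

\begin{lemma}\label{lem:jensen}
Let $0<\theta<d(\Omega)$. There is $C$ such that for all $v\in L^2(\RR^n)$, $\xi\in\RR^n$ and $M\geq1$,
$$
\norm{e^{-(D-\xi)^2}v}^2\leq CM^{-\theta}\big(\norm{v}^2+MO_\Omega(v)\big).
$$
\end{lemma}

\begin{proof}
By density we may take $v$ Schwartz. Let $F(x,\xi)=e^{-(D-\xi)^2}v(x)$. The function $t\mapsto e^{-it(D-\xi)^2}v(x)$ is bounded and holomorphic in the lower half-plane, and equals $F(x,\xi)$ at $t=-i$. By \eqref{gal},
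$$
\log|F(x,\xi)|\leq\int\log|U(t)v(x+2t\xi)|\,d\sigma(t).
$$
Next, $e^{|\xi|^2}F(x,\xi)$ is an entire function of $x-2i\xi$. If $\nu$ is normalized Lebesgue measure on $\{(y,\eta):|y|^2+4|\eta|^2\leq L^2\}$, it follows that
$$
\log|F(x,\xi)|\leq L^2+\int\log|F(x+y,\xi+\eta)|\,d\nu .
$$
Put $X=x+y+2t(\xi+\eta)$. For fixed $\eta$ the variable $y$ ranges over a ball, and for large $L$ all but a small proportion of these balls have large radius. We can therefore fix $L$ so that $\nu\{X\in\Omega\}\geq\theta$ for all $x,\xi,t$. Combining the two inequalities and using the convexity of the exponential,
\begin{align*}
|F(x,\xi)|^2&\leq CM^{-\theta}\exp\iint\log\big((1+M1_\Omega(X))|U(t)v(X)|^2\big)\,d\nu\,d\sigma\\
&\leq CM^{-\theta}\iint(1+M1_\Omega(X))|U(t)v(X)|^2\,d\nu\,d\sigma .
\end{align*}
Now integrate in $x$.
\end{proof}

Let $(\Delta-\lambda)u=f$, and put $v=1_{[-1,1]}(\Delta-\lambda)u$, so that $\norm{u-v}\leq\norm{f}$. We claim that
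\begin{equation}\label{schr}
\norm{v}^2\leq MO_\Omega(v),\qquad M=C\ang{\lambda}^\alpha .
\end{equation}

\emph{General thick sets.} The support of $\widehat v$ is covered by $O(\ang{\lambda}^{(n-1)/2})$ unit balls. For the center $\xi$ of one of them, $\norm{v}^2\lesssim\ang{\lambda}^{(n-1)/2}\norm{e^{-(D-\xi)^2}v}^2$. Apply Lemma~\ref{lem:jensen} with $M^\theta$ a large multiple of $\ang{\lambda}^{(n-1)/2}$, and absorb the term $\norm{v}^2$.

\emph{Case \textup{(A)}.} The set $\Omega'=\bigcup B(x_j,r)$ is thick; fix $0<\theta'<d(\Omega')$. Take $\varphi\in C_c^\infty(B(0,r))$ with $\norm{\widehat\varphi}=1$, and let $v_\xi=\widehat\varphi(D-\xi)v$. By Plancherel's theorem in $\xi$,
$$
\int|U(t)v_\xi|^2\,d\xi=(2\pi)^n|\varphi|^2*|U(t)v|^2 .
$$
Hence $\int\norm{v_\xi}^2d\xi=\norm{v}^2$ and, by the support of $\varphi$, $\int O_{\Omega'}(v_\xi)\,d\xi\leq O_\Omega(v)$. Also $\int\norm{e^{-(D-\xi)^2}v_\xi}^2d\xi=c\norm{v}^2$ with $c>0$. Apply Lemma~\ref{lem:jensen} to $\Omega'$ and $v_\xi$, and integrate in $\xi$:
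$$
c\norm{v}^2\leq CM^{-\theta'}\big(\norm{v}^2+MO_\Omega(v)\big).
$$
A large constant $M$ gives \eqref{schr}.

\emph{Case \textup{(B)}.} We use the Floquet reduction of \cite{W}. For $\eta\in[0,1]^n$ let $v_\eta$ be the periodization of $e^{-i\eta\cdot x}v$. By Parseval's identity, $\int|v_\eta(x)|^2d\eta=\sum_\ell|v(x+2\pi\ell)|^2$. By \eqref{gal}, $|(U(t)v)_\eta(x)|=|U(t)v_\eta(x-2t\eta)|$. With $w^\eta(t,x)=1_\Omega(x+2t\eta)$ for $0\leq t<2\pi$, we obtain
$$
O_\Omega(v)\gtrsim\int_{[0,1]^n}\int_{\torus^{1+n}}w^\eta|U(t)v_\eta|^2\,d\eta\gtrsim\norm{v}^2\inf_\eta I(w^\eta).
$$
The map $\eta\mapsto w^\eta$ is continuous into $L^q$. By \eqref{cont} and Proposition~\ref{prop:torus}, $I(w^\eta)$ is continuous and positive on $[0,1]^n$. This gives \eqref{schr}.

To finish, note that $\int|e^{-it\tau}-1|^2d\sigma(t)=2-2e^{-|\tau|}\leq2|\tau|$. Therefore $\int\norm{U(t)v-e^{-it\lambda}v}^2d\sigma\leq2\norm{f}\norm{v}$, and \eqref{schr} gives
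$$
\norm{v}^2\leq2M\norm{v}_{L^2(\Omega)}^2+4M\norm{f}\norm{v}.
$$
Thus $\norm{v}\lesssim M(\norm{v}_{L^2(\Omega)}+\norm{f})$. Since $\norm{u-v}\leq\norm{f}$, Theorem~\ref{thm:obs} follows.\qed

\subsection{Resolvent estimate}

To prove Theorem~\ref{thm:res} we argue as in \cite{W}, keeping track of $\alpha$. Take the inner product of the equation with $u$. For $s^2\leq m/2$, the real part gives $\norm{u}\lesssim\norm{f}$. For $s^2>m/2$ we use the imaginary part,
$$
|s|\,\norm{\sqrt\gamma u}^2\leq\norm{f}\norm{u}.
$$
Both $\norm{\gamma u}$ and $\norm{u}_{L^2(\Omega)}$ are $\lesssim\norm{\sqrt\gamma u}$. Theorem~\ref{thm:obs}, with $\lambda=s^2-m$ and source $f-is\gamma u$, therefore gives
$$
\norm{u}\lesssim\ang{s}^{2\alpha}\big(\norm{f}+(|s|\norm{f}\norm{u})^{1/2}\big).
$$
Hence $\norm{u}\lesssim\ang{s}^{1+4\alpha}\norm{f}$.\qed

\subsection{Proof of energy decay}

We use the following part of \cite[Theorem~2.4]{BT}.

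\begin{thm}[Borichev--Tomilov]
Suppose that $A$ generates a bounded $C_0$-semigroup on a Hilbert space and has no spectrum on $i\RR$. If $\norm{(A-is)^{-1}}=O(|s|^b)$ as $|s|\to\infty$, where $b>0$, then $\norm{e^{tA}A^{-1}}=O(t^{-1/b})$ as $t\to\infty$.
\end{thm}

The generator of \eqref{KG} is $A(u_0,u_1)=(u_1,-(\Delta+m)u_0-\gamma u_1)$, with domain $H^2\times H^1$. Its semigroup is contractive for the energy norm on $H^1\times L^2$.

By Theorem~\ref{thm:res} at $s$ and $-s$, the operator $\Delta+m+is\gamma-s^2$ and its adjoint are bounded below. So it has an inverse $\mathcal R(s)$, of norm $O(\ang{s}^{1+4\alpha})$ on $L^2$. Pairing the equation with $u$ and taking real parts gives $\norm{u}_{H^1}\lesssim\norm{f}_{H^{-1}}+\ang{s}\norm{u}$. Together with duality, this yields
$$
\norm{\mathcal R(s)}_{H^{-i}\to H^j}\lesssim\ang{s}^{1+4\alpha+i+j},\qquad i,j\in\{0,1\}.
$$
The unique solution of $(A-is)(u_0,u_1)=(f_0,f_1)$ is
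$$
u_0=-\mathcal R(s)\big(f_1+(\gamma+is)f_0\big),\qquad u_1=f_0+isu_0=\mathcal R(s)\big((\Delta+m)f_0-isf_1\big).
$$
Thus $A$ has no imaginary spectrum. For $|s|\geq1$, the last formula and $u_0=(u_1-f_0)/(is)$ give $\norm{(A-is)^{-1}}\lesssim|s|^{2+4\alpha}$. Hence \eqref{decay} holds with $\beta=1/(2+4\alpha)$, which gives both rates in Theorem~\ref{thm:decay}.

For the converse, suppose that no set $\{\gamma\geq\ep\}$ is thick. There are then points $x_j$ with $|\{\gamma\geq1/j\}\cap B(x_j,j)|\leq1/j$, so $\gamma_j=\gamma(\cdot+x_j)$ tends to zero locally in measure. Fix nonzero data in $H^2\times H^1$. Let $u^j$ be the solution with damping $\gamma_j$, and let $u^0$ be the undamped solution. For each $t$, Duhamel's formula and dominated convergence give
$$
\norm{(u^j-u^0,u^j_t-u^0_t)(t)}_{H^1\times L^2}\lesssim\int_0^t\norm{\gamma_ju^0_t(\tau)}\,d\tau\longrightarrow0 .
$$
By translation, a decay estimate for $\gamma$ holds for every $\gamma_j$ with the same constant. It would therefore hold for $u^0$, whose energy is conserved. This contradiction completes the proof of Theorem~\ref{thm:decay}.\qed

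\begin{thebibliography}{99}

\bibitem{AL} N. Anantharaman and M. L\'eautaud, \emph{Sharp polynomial decay rates for the damped wave equation on the torus}, with an appendix by S. Nonnenmacher, Anal. PDE \textbf{7} (2014), 159--214.

\bibitem{BT} A. Borichev and Y. Tomilov, \emph{Optimal polynomial decay of functions and operator semigroups}, Math. Ann. \textbf{347} (2010), 455--478.

\bibitem{B} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. \textbf{3} (1993), 107--156.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015), 351--389.

\bibitem{BJ} N. Burq and R. Joly, \emph{Exponential decay for the damped wave equation in unbounded domains}, Commun. Contemp. Math. \textbf{18} (2016), 1650012.

\bibitem{BZh} N. Burq and H. Zhu, \emph{Observability of Schr\"odinger propagators on tori in rough settings}, arXiv:2509.23965.

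\bibitem{BZw} N. Burq and M. Zworski, \emph{Rough controls for Schr\"odinger operators on 2-tori}, Ann. H. Lebesgue \textbf{2} (2019), 331--347.

\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem{GK} W. Green and P. Kleinhenz, \emph{Observability of Schr\"odinger equations in Euclidean space}, arXiv:2604.11695.

\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. \textbf{26} (2024), 875--917.

\bibitem{HJ} V. Havin and B. J\"oricke, \emph{The Uncertainty Principle in Harmonic Analysis}, Springer, Berlin, 1994.

\bibitem{IS} K. Inami and S. Suzuki, \emph{Equivalence between the energy decay of fractional damped Klein--Gordon equations and geometric conditions for damping coefficients}, Proc. Amer. Math. Soc. Ser. B \textbf{10} (2023), 422--430.

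\bibitem{LM} K. Le Balc'h and J. Martin, \emph{Observability estimates for the Schr\"odinger equation in the plane with periodic bounded potentials from measurable sets}, arXiv:2304.08050.

\bibitem{LS} M. Lindner and M. Seidel, \emph{An affirmative answer to a core issue on limit operators}, J. Funct. Anal. \textbf{267} (2014), 901--917.

\bibitem{M} L. Miller, \emph{Controllability cost of conservative systems: resolvent condition and transmutation}, J. Funct. Anal. \textbf{218} (2005), 425--444.

\bibitem{S} R. Stahn, \emph{Optimal decay rate for the wave equation on a square with constant damping on a strip}, Z. Angew. Math. Phys. \textbf{68} (2017), article 36.

\bibitem{W} J. Wunsch, \emph{Periodic damping gives polynomial energy decay}, Math. Res. Lett. \textbf{24} (2017), 571--580.

\bibitem{Z} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. \textbf{50} (1974), 189--201.

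\end{thebibliography}

\end{document}
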